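\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On Arthur's automorphy conjecture for real exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arthur expected the members of his unipotent packets to be unitary because he expected them to be automorphic. Their unitarity is now known. We prove automorphy for the packets attached to distinguished nilpotent orbits of the adjoint exceptional groups, on every real form inner to the split one. The result is not confined to the Langlands element: it covers each member that corresponds to an irreducible representation of Arthur's component group, apart from one packet for $F_4$ and the two-dimensional representation in two further packets. The proof isolates a single endoscopic term in the trace formula and evaluates it by means of a rigidity theorem for small automorphic representations.
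\end{abstract}

\section{Introduction}

Arthur's conjectures \cite{A1,A2} sort the discrete automorphic spectrum of a reductive group $G$ into packets, indexed by homomorphisms $\psi$ into the dual group $G^\vee$. The hardest to construct are the unipotent packets, for which $\psi$ is little more than a homomorphism from $SL(2,\C)$. For real groups the packets were defined by Adams, Barbasch, and Vogan \cite{ABV}, who attach to each member $\pi$ a representation $\tau_\pi$ of the component group of the centralizer of $\psi$.

The conjectures say that all members of a packet are automorphic, and hence unitary. Miller \cite{Mi}, and then Hundley and Miller \cite{HM}, proved the unitarity of one member, the Langlands element, in each unipotent packet of a split exceptional group. In most cases they did so by realizing it as a residue of a Borel Eisenstein series. Unitarity has since been proved for all members of all real packets; see \cite{AIMV} and its references. For the exceptional groups that proof is local and says nothing about automorphy.

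On the global side, Eisenstein series give the spherical members in all types \cite{Mo,KO,DHO,He}, and some very small members on non-split forms \cite{Ki,G}. Gan, Gurevich, and Jiang \cite{GGJ} used a theta correspondence to construct whole unipotent packets for $G_2$. We know of no general result on the remaining members for $F_4$, $E_6$, $E_7$, and $E_8$. This paper treats the packets whose nilpotent orbit $\cO^\vee$ is distinguished. Up to central twists there are $44$ of them.

\begin{thm}\label{thm:main}
Let $G_\R$ be a real form of an adjoint exceptional group, assumed inner to the split form if it has type $E_6$. Let $\psi$ be a unipotent Arthur parameter with $\cO^\vee$ distinguished, and let $\pi$ be a member of its packet for which $\tau_\pi$ is irreducible. Then $\pi$ occurs discretely in $L^2(\Gamma\bs G_\R(\R))$ for a congruence subgroup $\Gamma$ of a $\Q$-form of $G_\R$, except possibly when
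\begin{enumerate}[label=\roman*)]
\item $\cO^\vee=F_4(a_3)$ and $\psi(j)$ is a transposition; or
\item $\cO^\vee=F_4(a_3)$ or $E_8(a_7)$, $\psi(j)$ is a product of two disjoint transpositions, and $\dim\tau_\pi=2$.
\end{enumerate}
\end{thm}

\noindent
Here $\psi(j)$ is viewed in the centralizer $S_4$ or $S_5$ of $\psi(SL(2,\C))$. We deduce this from Theorem~\ref{thm:precise}, which also specifies the Hecke eigenvalues and replaces irreducibility by the nonvanishing of one character value.

Residues alone cannot be expected to prove such a statement, since many of the forms Arthur predicts are cuspidal. We use residues only on an endoscopic group $H$, and carry them to $G$ with the trace formula. That endoscopy should govern these packets is Arthur's idea \cite{A2}, and isolating one endoscopic term with test functions supported on elliptic elements is a familiar device (see, e.g., \cite{A4,Ha}). The difficulty is that nothing is known in general about the rest of the spectrum of $H$: an unknown cusp form with the same Hecke eigenvalues as the residue could cancel its contribution.

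We therefore choose $H$ so that the orbit is \emph{semiregular} in $H^\vee$, and prove that no such form exists. Theorem~\ref{thm:rigid} says that an automorphic representation which looks like the semiregular residue at enough primes is a twist of it at every place, including the real one. Rigidity of this kind was proved for minimal representations by Kobayashi and Savin \cite{KS}. Our argument is different, and relies on the work of Gomez, Gourevitch, and Sahi on Fourier coefficients \cite{GGS}. Only the regular elliptic part of the trace formula is stabilized, so the weighted fundamental lemma is not needed.

These results fall short of the full conjecture. Besides the exceptions in Theorem~\ref{thm:main}, we do not treat non-distinguished orbits or the outer forms of $E_6$, and we obtain no formula for multiplicities. Nor do we prove that $\tau_\pi$ is always irreducible. It is so for every member occurring with multiplicity one in the stable character of the packet, and for ten of the $44$ parameters Theorem~\ref{thm:precise} imposes no condition on $\tau_\pi$ at all.

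\section{Unipotent Arthur parameters}\label{sec:params}

Let $G^*$ be a split adjoint exceptional group over $\Q$, with split maximal torus $T$ and Weyl group $W$, and let $G_\R$ be an inner form of $G^*$ over $\R$. The complex dual group $G^\vee$ is simply connected. We write $T^\vee$ for its maximal torus, $\Phi$ for its root system, and $Z$ for its center, and put $\fa^*=X^*(T)\otimes\R=X_*(T^\vee)\otimes\R$.

A unipotent Arthur parameter is a homomorphism $\psi:W_\R\times SL(2,\C)\to G^\vee$ which is algebraic on $SL(2,\C)$ and trivial on $\C^*\subset W_\R=\C^*\cup j\C^*$. It determines a nilpotent orbit $\cO^\vee$, the half $\lambda\in\fa^*$ of a neutral element for $\cO^\vee$, and an element $\sigma=\psi(j)$ with $\sigma^2=1$. We assume throughout that $\cO^\vee$ is distinguished, i.e., that the centralizer $A$ of $\psi(SL(2,\C))$ is finite. Then $\cO^\vee$ is even, and $A=\bar A\times Z$ with $\bar A$ a symmetric group on at most five letters \cite[\S8.2, \S8.4]{CM}. The component group $A_\psi$ of $\psi$ is the centralizer of $\sigma$ in $A$.

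The packet of $\psi$ is a finite set of irreducible representations $\pi$ of $G_\R(\R)$. Each carries a sign $\epsilon_\pi$ and a nonzero representation $\tau_\pi$ of $A_\psi$, on which $Z$ acts by a character. For $s\in A_\psi$ put
\[
\eta_\psi(s)\ =\ \sum_\pi\epsilon_\pi\,\tr\tau_\pi(s)\,\pi\,.
\]
Let $H$ be the split group whose dual is the (connected) centralizer $H^\vee$ of $s$ in $G^\vee$. Then $\psi$ is also a parameter for $H$; let $\eta^H_\psi$ be the stable character of its packet on $H(\R)$. The endoscopic character identity \cite[Chapter~26, Theorem~26.25]{ABV} states that
\begin{equation}\label{eq:endoscopy}
\eta^H_\psi(f^H)\ =\ C\,\eta_\psi(s)(f)
\end{equation}
whenever $f^H$ is a Langlands--Shelstad transfer \cite{Sh} of $f\in C_c^\infty(G_\R(\R))$. Here and below, $C$ denotes a nonzero constant which may change from line to line.

Call $s\in\bar A$ \emph{self-centralizing} if its centralizer in $\bar A$ is the cyclic group $\la s\ra$.

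\begin{thm}\label{thm:precise}
Let $s\in\bar A$ be self-centralizing and commute with $\sigma$. Let $q_1\equiv1\pmod{120}$ and $q_2\equiv3\pmod4$ be primes. There are an inner form $G$ of $G^*$ over $\Q$ with real form $G_\R$, and a homomorphism $\chi:(\Z/q_1q_2\Z)^*\to\la s,\sigma\ra$, with the following property. Every member $\pi$ of the packet of $\psi$ with $\tr\tau_\pi(s)\neq0$ is the archimedean component of an irreducible subrepresentation of $L^2(G(\Q)\bs G(\A))$ which is unramified, with Satake parameter $\chi(p)p^{\lambda}$, at every prime $p\neq q_1,q_2$.
\end{thm}

\subsection{Deduction of Theorem~\ref{thm:main}}

For $K_f$ compact open, $G(\Q)\bs G(\A)/K_f$ is a finite union of quotients $\Gamma\bs G(\R)$ by congruence subgroups. So we need only find a self-centralizing $s\in A_\psi$ at which a given irreducible character does not vanish. The self-centralizing elements are the identity of $S_1$, the nontrivial elements of $S_2$ and $S_3$, the elements of order $3$ or $4$ in $S_4$, and those of order $4$, $5$, or $6$ in $S_5$.

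Suppose first that $\sigma\in Z$, so $A_\psi=A$. For $S_1$ and $S_2$ there is nothing to check. No irreducible character of $S_3$ vanishes at a $3$-cycle. An irreducible character of $S_4$ (resp.\ $S_5$) vanishes at a $3$-cycle (resp.\ $5$-cycle) only if it has degree $3$ (resp.\ $5$), and then it equals $\pm1$ at a $4$-cycle.

Now let $\sigma$ have nontrivial image in $\bar A$. If $\bar A=S_2$ or $S_3$, then $A_\psi/Z$ has order two and we take $s$ to be this image. For a transposition in $S_5$ we have $A_\psi=S_2\times S_3$, and no irreducible character vanishes at an element of order $6$. For a double transposition in $S_4$ or $S_5$, the group $A_\psi$ is dihedral of order $8$, and only its character of degree two vanishes at a $4$-cycle. The one remaining case is a transposition in $S_4$. The groups $S_4$ and $S_5$ occur only for $F_4(a_3)$ and $E_8(a_7)$, so Theorem~\ref{thm:main} follows.

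\section{Self-centralizing elements and their centralizers}\label{sec:elements}

Fix $s$ as in Theorem~\ref{thm:precise}, and conjugate it into $T^\vee$. The centralizer of $\psi(SL(2,\C))$ in $H^\vee$ is $\la s\ra Z$, which is central in $H^\vee$. Hence $H^\vee$ is semisimple and
\begin{equation}\label{eq:center}
\sigma\ \in\ Z(H^\vee)\ =\ \la s\ra Z\,.
\end{equation}
A nilpotent orbit of a semisimple group is called \emph{semiregular} if the centralizer of the corresponding $SL(2,\C)$ is the center. Thus the orbit $\cO^\vee_H$ of $H^\vee$ defined by $\psi$ is semiregular. The semiregular orbits of simple groups are the principal orbits and
\begin{equation}\label{eq:semiregular}
E_6(a_1),\quad E_7(a_1),\quad E_7(a_2),\quad E_8(a_1),\quad E_8(a_2),\quad D_n(a_k)\ \ (1\le k\le \tfrac n2-1)\,,
\end{equation}
where $D_n(a_k)$ has partition $[2n-2k-1,2k+1]$. If $\bar A$ is trivial then $H=G^*$. The other cases are listed in Table~\ref{tab:cases}, which is extracted from \cite{So}.

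\begin{table}[h]
\[
\begin{array}{|c|c|l||c|c|l|}
\hline
\cO^\vee&\bar A&\cO^\vee_H&\cO^\vee&\bar A&\cO^\vee_H\\
\hline
F_4(a_1)&S_2&B_4&G_2(a_1)&S_3&A_1+\tilde A_1,\ \ A_2\\
F_4(a_2)&S_2&C_3+A_1&E_7(a_5)&S_3&D_6(a_2)+A_1,\ \ A_5+A_2\\
E_6(a_3)&S_2&A_5+A_1&E_8(b_5)&S_3&E_7(a_2)+A_1,\ \ E_6+A_2\\
E_7(a_3)&S_2&D_6+A_1&E_8(a_6)&S_3&D_8(a_2),\ \ A_8\\
E_7(a_4)&S_2&D_6(a_1)+A_1&E_8(b_6)&S_3&D_8(a_3),\ \ E_6(a_1)+A_2\\
E_8(a_3)&S_2&E_7+A_1&F_4(a_3)&S_4&A_2+\tilde A_2,\ \ A_3+\tilde A_1\\
E_8(a_4)&S_2&D_8&E_8(a_7)&S_5&D_5(a_1)+A_3,\ \ A_4+A_4,\\
E_8(b_4)&S_2&E_7(a_1)+A_1&&&A_5+A_2+A_1\\
E_8(a_5)&S_2&D_8(a_1)&&&\\
\hline
\end{array}
\]
\caption{The orbits $\cO_H^\vee$ for self-centralizing $s\ne1$, in increasing order of $s$. Omitting the symbols $(a_k)$ gives the type of $H^\vee$.}
\label{tab:cases}
\end{table}

\begin{lem}\label{lem:conj}
The element $s$ is not conjugate to $zs$ for any $z\neq1$ in $Z$. The elements of order at most two in $Z(H^\vee)$ are pairwise nonconjugate in $G^\vee$.
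\end{lem}
\begin{proof}
If the orders of $s$ and $Z$ are coprime, then $zs$ and $s$ have different orders and $Z(H^\vee)$ is cyclic, so both claims hold. Otherwise $G^\vee=E_7$ and $H^\vee$ has type $D_6+A_1$. Then $Z(H^\vee)$ is generated by $Z$ and $\beta^\vee(-1)$ for a root $\beta$. Its four elements have the distinct traces $\pm56,\pm8$ on the $56$-dimensional representation.
\end{proof}

The next lemma will let us recover a Satake parameter for $H$ from its image in $G^\vee$. For $t\in T^\vee$ put $\Phi_t=\{\alpha\in\Phi\,|\,\alpha(t)=1\}$. For a closed subsystem $\Phi'\subset\Phi$, let $\rho(\Phi')\in\fa^*$ be half the sum of its positive coroots. Fix a $W$-invariant norm on $\fa^*$, with coroots of squared length $2$ in the simply-laced cases. From now on $\lambda$ is the half neutral element of $\cO_H^\vee$ that is dominant for $H$.

\begin{lem}\label{lem:norm}
Let $x\in T^\vee$ satisfy $\Phi_x=\Phi_s$, let $w\in W$, and put $t=wx$. If $t\in Z(H^\vee)$, then $w\lambda$ lies in the orbit of $\lambda$ under the Weyl group of $H$. Otherwise $\|\rho(\Phi_s\cap\Phi_t)\|<\|\lambda\|$.
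\end{lem}
\begin{proof}
If $t\in Z(H^\vee)$, then $\Phi_s\subset\Phi_t=w\Phi_s$, so $w$ preserves $\Phi_s$. The first claim follows because the weighted diagram of $\cO_H^\vee$ is invariant under diagram automorphisms.

Otherwise $\Phi'=\Phi_s\cap\Phi_t$ is a proper subsystem of $\Phi_s$. Then $2\rho(\Phi')$ is the neutral element of a non-principal orbit of $H^\vee$. Its weighted diagram has entries at most $2$, not all equal to $2$, and so $\|\rho(\Phi')\|<\|\rho(\Phi_s)\|$. This settles the case of principal $\cO^\vee_H$.

In the other cases $\Phi_s=\Phi_1\sqcup\Phi_2$. Here $\Phi_1$ is irreducible and carries the non-principal orbit, while $\Phi_2$ consists of all roots orthogonal to $\Phi_1$ and has smaller rank. If $\Phi_1\subset\Phi_t=w\Phi_1\sqcup w\Phi_2$, then $w\Phi_1=\Phi_1$, hence $w\Phi_2=\Phi_2$ and $t$ is central. So $\Phi'\cap\Phi_1$ is a proper subsystem of $\Phi_1$. Let $\lambda_1$ be the component of $\lambda$ along $\Phi_1$. In six cases $\|\lambda_1\|^2$ exceeds the largest value of $\|\rho\|^2$ on proper subsystems of $\Phi_1$, which suffices:
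\[
\begin{array}{c|cccccc}
&D_5(a_1)&D_6(a_1)&D_8(a_1)&E_6(a_1)&E_7(a_1)&E_7(a_2)\\
\hline
\|\lambda_1\|^2&15&31&92&42&231/2&159/2\\
\text{largest }\|\rho\|^2&14\ (D_4)&30\ (D_5)&91\ (D_7)&30\ (D_5)&78\ (E_6)&78\ (E_6)
\end{array}
\]

For $D_6(a_2)+A_1$ in $E_7$ we have $\|\lambda\|^2=39/2$. Modulo $Z$, the elements $x$ and $t$ are $\beta^\vee(-1)$ and $\gamma^\vee(-1)$ for roots $\gamma\neq\pm\beta$. The system $\Phi'$ has type $D_4+3A_1$ if $\beta\perp\gamma$, and type $A_5$ otherwise. Hence $\|\rho(\Phi')\|^2$ is $31/2$ or $35/2$.

For $D_8(a_2)$ and $D_8(a_3)$ in $E_8$ we have $\|\lambda\|^2=60$ and $44$. In the usual coordinates $\Phi_s=\{\pm e_i\pm e_j\}$, and $\Phi_t$ consists of the roots having even inner product with a lattice vector of squared length $4$. Since $t\ne x$, this vector has shape $(\pm1^4,0^4)$ or $(\pm\frac32,\pm\frac12^{\,7})$. Then $\Phi'$ has type $D_4+D_4$ or $A_7$, and $\|\rho(\Phi')\|^2$ is $28$ or $42$.
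\end{proof}

\section{Properties of spherical representations}\label{sec:spherical}

In this section and the next, $H$ is any split semisimple group over $\Q$. We denote its Lie algebra by $\fh$, a Borel subgroup by $B=TN$, and its simple roots by $\Sigma$. Let $\cO_H^\vee$ be a distinguished orbit of $H^\vee$, with dominant half neutral element $\lambda$. Put
\[
\Sigma_0\ =\ \{\alpha\in\Sigma\,|\,\la\lambda,\alpha^\vee\ra=0\}\,,
\]
and let $P=LU$ be the standard parabolic subgroup defined by $\Sigma_0$. Let $\cO\subset\fh$ be the geometric orbit of the sum of root vectors $\sum_{\alpha\in\Sigma_0}X_{-\alpha}$. It is the Barbasch--Vogan dual of $\cO_H^\vee$ \cite[Appendix]{BV}.

Write $I_v(\mu)$ and $I^L_v(\mu)$ for the principal series of $H(\Q_v)$ and $L(\Q_v)$ obtained by normalized induction from $|\cdot|_v^\mu$. Let $J_v$ be the spherical constituent of $I_v(\lambda)$.

A continuous homomorphism $\xi:\Q_v^*\to Z(H^\vee)$ is the same as a character of $T(\Q_v)$ which is trivial on all coroots. It extends uniquely to a character of $H(\Q_v)$ trivial on the image of the simply connected cover. Likewise a homomorphism $\Q^*\bs\A^*\to Z(H^\vee)$ gives an automorphic character of $H(\A)$. By a \emph{twist} we mean the tensor product with a character of this kind.

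Let $Y\in\fh$ be nilpotent, and let $\fh=\bigoplus\fh_i$ be the grading by a neutral element for which $Y\in\fh_{-2}$. The Killing form and a fixed additive character attach to $Y$ a character $\theta_Y$ of $U_Y=\exp\bigoplus_{i\ge2}\fh_i$. We say that $Y$ \emph{occurs} in a $p$-adic representation if its $(U_Y,\theta_Y)$-coinvariants are nonzero. We say that $Y\in\fh(\Q)$ occurs in a space of automorphic forms if the Fourier coefficient against $(U_Y,\theta_Y)$ does not vanish identically on it.

\begin{thm}\label{thm:local}
The representations $J_v$ have the following properties.
\begin{enumerate}[label=\textnormal{\arabic*)}]
\item\label{l:sub} $J_v$ is the unique irreducible subrepresentation of $I_v(-\lambda)$.
\item\label{l:res} $J=\bigotimes_vJ_v$ occurs discretely in $L^2(H(\Q)\bs H(\A))$.
\item\label{l:ind} No twist of $J_p$ is a direct summand of a representation unitarily induced from a proper parabolic subgroup.
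\item\label{l:ell} Let $S$ be an elliptic maximal torus of $H$ over $\Q_p$. The sum of the character of $J_p$ over the conjugacy classes in the stable class of $\gamma\in S(\Q_p)$ is nonzero on open sets of regular $\gamma$ arbitrarily near the identity.
\item\label{l:wf} For large $p$, some element of $\cO(\Q_p)$ occurs in $J_p$, and every $Y$ occurring in $J_p$ lies in the Zariski closure of $\cO$.
\item\label{l:gen} If the roots in $\Sigma_0$ are mutually orthogonal, then $I^L_p(-\lambda)$ is the only generic constituent of the normalized Jacquet module of $J_p$ along $P$.
\end{enumerate}
In addition:
\begin{enumerate}[label=\textnormal{\arabic*)},start=7]
\item\label{l:bound} Let $t\in T^\vee$ be compact and $\nu\in\fa^*$. If the spherical representation of $H(\Q_p)$ with Satake parameter $t\,p^\nu$ is unitary, then $\|\nu\|\le\|\rho(\Phi')\|$, where $\Phi'$ is the root system of the centralizer of $t$ in $H^\vee$.
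\end{enumerate}
\end{thm}
\begin{proof}
Since $\lambda$ is real, $J_v$ is the pullback of the corresponding representation of the adjoint group. We may therefore quote results about it that are stated for adjoint groups.

\ref{l:sub} The representation $I_v^L(-\lambda)$ is irreducible, and tempered up to an unramified character of $L$. So this is the Langlands classification, together with the Gindikin--Karpelevich formula.

\ref{l:res} This is due to M\oe glin \cite{Mo} for classical groups and Miller \cite{Mi} for exceptional groups. A uniform proof is given in \cite{He}.

\ref{l:ind} The Aubert dual of $J_p$ is the generic discrete series representation $\delta$ attached to $\cO^\vee_H$ \cite{KL,BM1,Au}. Aubert duality exchanges the central exponents along opposite parabolic subgroups. By Casselman's criterion for $\delta$, no central exponent of $J_p$ along a proper parabolic subgroup is unitary. A summand of a unitarily induced representation has such an exponent, by Frobenius reciprocity.

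\ref{l:ell} On elliptic elements the character of $J_p$ is $\pm$ that of $\delta$. In the local character expansion of $\delta$ the constant term is a nonzero multiple of the formal degree \cite{Ro}. The other terms are homogeneous of nonzero degree on the Lie algebra, and remain so after summing over a stable class. So they cannot cancel the constant term.

\ref{l:wf} For large $p$ the geometric wavefront set of $J_p$ is the closure of $\cO$ \cite{CMO}. The maximal orbits in the wavefront set are the maximal orbits that occur \cite{MW1}.

\ref{l:gen} By part \ref{l:sub}, $I_p^L(-\lambda)$ is one generic constituent. Any generic constituent restricts, on each $SL(2)$ factor of $L$, to a Steinberg or irreducible principal series representation. Its Iwahori-fixed vectors therefore contain the sign character of the finite Hecke algebra of $L$. So it suffices to show that the sign character of the Weyl group $W_L$ occurs at most once in the Iwahori-fixed vectors of $J_p$.

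As a Weyl group module, those vectors embed in the cohomology $H^*(\mathcal B_e)$ of the Springer fiber of $e\in\cO_H^\vee$, normalized so that $H^0$ is trivial \cite{KL,BM1}. By \cite{BoM}, the multiplicity of the sign character of $W_L$ in $H^*(\mathcal B_e)$ is the total Betti number of the variety of parabolic subalgebras of type $\Sigma_0$ whose nilradical contains $e$. As $e$ is even, this variety is one point, the Jacobson--Morozov parabolic.

\ref{l:bound} By the reduction to real infinitesimal character \cite{BM2,BC}, the Iwahori-fixed vectors give a unitary module, with central character $\nu$, for the graded Hecke algebra of $\Phi'$. The Casimir inequality \cite{BCT} bounds $\|\nu\|$ by the norm of the central character $\rho(\Phi')$ of its trivial module.
\end{proof}

\section{Rigidity for semiregular orbits}\label{sec:rigid}

Assume now that $\cO_H^\vee$ is semiregular. Let $\fh=\bigoplus\fh_i$ be the grading by the dominant neutral element of $\cO$, and let $\Omega=\cO\cap\fh_{-2}$, a Zariski open subset of $\fh_{-2}$.

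\begin{lem}\label{lem:orbit}
The roots in $\Sigma_0$ are mutually orthogonal, and $\fh_i=0$ for $i>2$. Every element of $\Omega(\Q)$ is $H(\Q)$-conjugate to $\sum_{\alpha\in\Sigma_0}a_\alpha X_{-\alpha}$ for some $a_\alpha\in\Q^*$.
\end{lem}
\begin{proof}
We may treat each simple factor separately. For a principal orbit, $\Sigma_0$ is empty and $\cO=0$. For $E_n(a_1)$, the set $\Sigma_0$ has one element, $\cO$ is the minimal orbit, and $\fh_{-2}$ is a root space.

For $E_7(a_2)$ and $E_8(a_2)$, we have $\Sigma_0=\{\alpha_4,\alpha_6\}$ and $\cO=2A_1$. Here $\fh_{-2}$ is the vector representation of a split spin group of type $D_5$ or $D_7$ with Lie algebra in $\fh_0$, and $\Omega$ is the set of anisotropic vectors. The rational points of that spin group act transitively on the vectors of each nonzero length. So each element of $\Omega(\Q)$ is conjugate to a sum of root vectors for two orthogonal roots. All such pairs of roots are Weyl conjugate.

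For $D_n(a_k)$, the set $\Sigma_0$ consists of $k$ roots $e_i-e_{i+1}$ involving disjoint pairs of indices, and $\cO$ has partition $[2^{2k},1^{2n-4k}]$. Here $\fh_{-2}$ is the space of alternating forms in $2k$ variables, and $\Omega$ is the set of nondegenerate ones. Under $SL(2k,\Q)$ such a form is equivalent to a sum of root vectors for the roots $-e_{2i-1}-e_{2i}$, $i\le k$. Since $2k<n$, this set of roots is Weyl conjugate to $-\Sigma_0$.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $X$ be a subset of $(\Z/m\Z)^*$ which generates this group and contains more than a quarter of its elements. Let $\Pi$ be an irreducible space of automorphic forms on $H(\A)$. Suppose that $\Pi_p$ is an unramified twist $\zeta_p\otimes J_p$ for all large primes $p$ with residue class in $X$. Then $\Pi$ is isomorphic to a twist of $J=\bigotimes_vJ_v$.
\end{thm}
\begin{proof}
Let $\mathcal P$ be the set of primes in the statement, taken large enough for part \ref{l:wf} of Theorem~\ref{thm:local}.

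\emph{Step 1: some $Y\in\Omega(\Q)$ occurs in $\Pi$.} Fix $p\in\mathcal P$. The group $V=\exp\fh_2$ is abelian, and it equals $U_Y$ for every $Y\in\Omega$. By part \ref{l:wf}, some $Y_p\in\Omega(\Q_p)$ occurs in $\Pi_p$. Choose $\phi\in C_c^\infty(V(\Q_p))$ whose Fourier transform $\hat\phi(Y)=\int\phi\,\theta_Y$ is supported in $\Omega(\Q_p)$ and is nonzero at $Y_p$. Then $\Pi_p(\phi)$ acts on the $\theta_{Y_p}$-coinvariants by a nonzero scalar. Hence $\varphi'=\Pi(\phi)\varphi$ is nonzero for some $\varphi\in\Pi$.

By weak approximation, $\varphi'(g)\neq0$ for some $g\in H(\A)$ with $g_p=1$. The $Y$-th Fourier coefficient of the nonzero function $u\mapsto\varphi'(ug)$ on $V(\Q)\bs V(\A)$ is $\hat\phi(Y)$ times that of $u\mapsto\varphi(ug)$. So one of these coefficients is nonzero with $Y\in\Omega(\Q)$.

\emph{Step 2: the constant term along $P$ is generic.} Anything that occurs in $\Pi$ occurs in $\Pi_p$. By part \ref{l:wf}, the orbit of $Y$ is thus maximal among the orbits occurring in $\Pi$. For such a $Y$, Gomez, Gourevitch, and Sahi \cite[\S8]{GGS} prove that the degenerate Fourier coefficient attached to \emph{any} Whittaker pair containing $Y$ is nonzero on $\Pi$. By Lemma~\ref{lem:orbit} we may take $Y=\sum_{\Sigma_0}a_\alpha X_{-\alpha}$, and pair it with the element on which all simple roots take the value $2$. We obtain
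\begin{equation}\label{eq:whit}
\int_{N(\Q)\bs N(\A)}\varphi(n)\,\theta(n)^{-1}\,dn\ \neq\ 0\qquad\text{for some }\varphi\in\Pi\,,
\end{equation}
where $\theta$ is a character which is trivial on $U(\A)$ and nondegenerate on $(N\cap L)(\A)$.

\emph{Step 3: the cuspidal support.} The normalized constant term along $P$ is an $L(\A)$-equivariant map from $\Pi$ to the space of automorphic forms on $L(\A)$. That space is a direct sum over cuspidal supports $(M,\tau)$ \cite[III.3.2]{MW2}. By \eqref{eq:whit}, the projection $\mathcal V$ of the image to one of the summands has a nonzero Whittaker coefficient.

Let $p\in\mathcal P$. As a representation of $L(\Q_p)$, the space $\mathcal V$ is a quotient of a sum of copies of the Jacquet module of $\Pi_p$, and it has a generic constituent. By part \ref{l:gen} of Theorem~\ref{thm:local}, that constituent is $\zeta_p\otimes I^L_p(-\lambda)$. All constituents of $\mathcal V$ have the same supercuspidal support as $\tau_p$. Therefore
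\begin{equation}\label{eq:support}
\tau_p\ \text{ has supercuspidal support }\ \zeta_p\,|\cdot|_p^{-\lambda}\qquad(p\in\mathcal P)\,.
\end{equation}
This character is fixed by $W_L$, and is trivial on the coroots of $L$.

Suppose $M\neq T$, and let $\alpha\in\Sigma_0$ be a root of $M$. Restricting $\tau$ to the corresponding $SL(2)$ and extending to $GL(2)$ gives a unitary cuspidal representation. By \eqref{eq:support}, its normalized Hecke eigenvalues satisfy $|a_p|^2=4$ for almost all $p\in\mathcal P$. The Rankin--Selberg method gives $\sum_p|a_p|^2p^{-z}\sim-\log(z-1)$ as $z\to1^+$. This is impossible, as $\mathcal P$ has Dirichlet density greater than $1/4$. Hence $M=T$.

\emph{Step 4: conclusion.} The constant term of $\Pi$ along $B$ now has a nonzero component with an exponent $\xi\,|\cdot|^{-\lambda}$, where $\xi$ is a character of $T(\Q)\bs T(\A)$ and $\xi_p=\zeta_p$ for $p\in\mathcal P$. For each root $\alpha$, the Hecke character $\xi\circ\alpha^\vee$ is trivial at all $p\in\mathcal P$. It therefore has finite order. Since $X$ generates $(\Z/m\Z)^*$, Dirichlet's theorem shows that it is trivial. So $\xi$ extends to an automorphic character of $H(\A)$.

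Taking the coefficient of a highest logarithmic term in this component gives an embedding of $\Pi$ in $\xi\otimes\bigotimes_vI_v(-\lambda)$. Part \ref{l:sub} of Theorem~\ref{thm:local} now gives $\Pi_v\cong\xi_v\otimes J_v$ at every place.
\end{proof}

\section{A comparison of trace formulas}\label{sec:compare}

We return to the endoscopic group $H$ of Section~\ref{sec:elements} and the primes $q_1,q_2$ of Theorem~\ref{thm:precise}. By \cite[Proposition~2.6]{Ko} there is an inner form $G$ of $G^*$ over $\Q$ with real form $G_\R$ which is split at every prime other than $q_1$.

Let $I^G(f)$ denote the discrete part of Arthur's trace formula \cite[\S4]{A3}. It is the trace of $f$ on the discrete spectrum of $L^2(G(\Q)\bs G(\A))$, plus a linear combination of characters of direct summands of representations unitarily induced from proper parabolic subgroups. It converges absolutely when $f_\infty$ is finite under a maximal compact subgroup \cite{Mu}, and all archimedean test functions below are taken to be of this kind. Each such $f_\infty$ has a transfer $f_\infty^H$ of the same kind \cite{Sh,CD}.

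Let $c=(c_p)_{p\neq q_1,q_2}$ be a family of semisimple classes in $G^\vee$. Write $I^G_c$ for the part of $I^G$ coming from representations that are unramified outside $q_1,q_2$ with Satake parameters $c_p$. Write $I_c^H$ for the part of $I^H$ coming from representations whose Satake parameters map to $c_p$. We regard both as distributions at the places $\infty,q_1,q_2$.

\begin{prop}\label{prop:compare}
For $q=q_1,q_2$, let $f^H_q\in C_c^\infty(H(\Q_q))$ be supported on strongly $G$-regular elliptic elements, with orbital integrals constant on stable classes. Then:
\begin{enumerate}[label=\textnormal{\arabic*)}]
\item $I^H_c(f^H_\infty f^H_{q_1}f^H_{q_2})=0$ for any function $f^H_\infty$ on $H(\R)$ whose stable orbital integrals vanish;
\item there are $f_q\in C_c^\infty(G(\Q_q))$ and $C\neq0$ such that
\[
I^G_c(f_\infty f_{q_1}f_{q_2})\ =\ C\,I^H_c(f^H_\infty f^H_{q_1}f^H_{q_2})
\]
for all $f_\infty$ and any transfer $f_\infty^H$ of $f_\infty$.
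\end{enumerate}
\end{prop}
\begin{proof}
Since $G^*$ is split and $G^\vee$ is simply connected, the elliptic endoscopic data of $G$ are the same over $\Q$ and over each $\Q_q$. They correspond to the conjugacy classes, modulo $Z$, of semisimple elements of $G^\vee$ with semisimple centralizer. The endoscopic groups are split, with the obvious embeddings of $L$-groups. By Lemma~\ref{lem:conj}, the datum given by $s$ has no outer automorphisms.

The conjugacy classes in a strongly regular elliptic stable class of $G(\Q_q)$ form a torsor under a finite abelian group. Up to nonzero factors, the Fourier coefficients on this group of the orbital integrals of $f_q$ are the values of the various endoscopic transfers of $f_q$ at the stable classes lying over the given one \cite[\S2]{A4}. Every elliptic torus of $H$ transfers to $G$ over $\Q_q$ \cite[\S10]{Ko}. By Fourier inversion there is thus a function $f_q$, supported on strongly regular elliptic elements, which transfers to $f_q^H$ on $H$ and to zero for every other elliptic endoscopic datum.

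Let $h$ lie in the spherical Hecke algebra of $G$ away from $q_1,q_2$, and let $h^H$ be its image in that of $H$. By the fundamental lemma \cite{N,W,Ha}, $f^H=f_\infty^Hf_{q_1}^Hf_{q_2}^Hh^H$ is a transfer of $f=f_\infty f_{q_1}f_{q_2}h$. Both functions are cuspidal at two places. By \cite[Theorem~7.1]{A3} and the conditions on the supports, $I^G(f)$ and $I^H(f^H)$ equal the strongly regular elliptic parts of the geometric sides of the two trace formulas.

Those parts are stabilized in \cite{L} and \cite[\S6.4]{KoS}. For $G$ the result is a sum over elliptic endoscopic data, in which only $H$ survives by the choice of $f_{q_1}$. Thus
\begin{equation}\label{eq:stabG}
I^G(f)\ =\ C\,S^H(f^H)\,,
\end{equation}
where $S^H(f^H)$ is a weighted sum of adelic stable orbital integrals of $f^H$.

For $H$, a stable class with centralizer $S$ contributes a sum of $\kappa$-orbital integrals, where $\kappa$ runs over the Galois-fixed points of the dual torus of $S$ modulo $Z(H^\vee)$. Only tori that are elliptic at $q_1$ contribute. For these, any $\kappa\neq1$ restricts to a nontrivial character of the group parameterizing the conjugacy classes in the local stable class. The $\kappa$-orbital integral of $f^H_{q_1}$ then vanishes. Hence
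\begin{equation}\label{eq:stabH}
I^H(f^H)\ =\ S^H(f^H)\,,
\end{equation}
and this holds for every function $f^H_\infty$ on $H(\R)$.

It remains to separate the Hecke eigenvalues. As functions of $h$, both $I^G(f)$ and $I^H(f^H)$ are absolutely convergent sums $\sum_ca(c)\hat h(c)$. Here $c$ ranges over a compact space on which the Satake transforms $\hat h$ separate points and are closed under complex conjugation, because all the representations involved are unitary. By the Stone--Weierstrass theorem such a sum determines its coefficients $a(c)$. Part 1) therefore follows from \eqref{eq:stabH}, and part 2) from \eqref{eq:stabG} and \eqref{eq:stabH}.
\end{proof}

\section{Proof of Theorem~\ref{thm:precise}}\label{sec:proof}

The order $n$ of $s$ is at most $6$, so $2n$ divides $q_1-1$. Choose an even surjective character $\chi_1:(\Z/q_1\Z)^*\to\la s\ra$. Let $\chi_2:(\Z/q_2\Z)^*\to\la\sigma\ra$ be the homomorphism with $\chi_2(-1)=\sigma$, and put $\chi=\chi_1\chi_2$. By \eqref{eq:center}, $\chi$ takes values in $Z(H^\vee)$. We view it also as an automorphic character of $H(\A)$. We apply Proposition~\ref{prop:compare} with
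\[
c_p\ =\ \chi(p)\,p^\lambda\,.
\]

\medskip
\noindent\textbf{The contribution of $H$.}
Let $X\subset(\Z/q_1q_2\Z)^*$ be the set of classes whose image under $\chi$ generates the cyclic group $Z(H^\vee)/Z$. It generates $(\Z/q_1q_2\Z)^*$, and it contains at least a third of the classes because $n\le6$. For a prime $p$ with class in $X$, the centralizer of $\chi(p)$ in $G^\vee$ is $H^\vee$.

Let $\Pi$ be a representation contributing to $I^H_c$, and let $p$ be such a prime. Then $\Pi_p$ is unitary and spherical, with Satake parameter $t\,p^{w\lambda}$, where $t=w\chi(p)$ for some $w\in W$. Part \ref{l:bound} of Theorem~\ref{thm:local} gives $\|\lambda\|\le\|\rho(\Phi_s\cap\Phi_t)\|$. By Lemma~\ref{lem:norm}, $t$ is central in $H^\vee$ and $\Pi_p$ is an unramified twist of $J_p$.

By part \ref{l:ind} of Theorem~\ref{thm:local}, $\Pi$ does not come from a proper parabolic subgroup, so it lies in the discrete spectrum. Theorem~\ref{thm:rigid} now shows that $\Pi\cong\xi\otimes J$ for a Dirichlet character $\xi$ with values in $Z(H^\vee)$, unramified outside $q_1,q_2$. There are finitely many such $\xi$.

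For all $p\ne q_1,q_2$, the compact parts $\xi(p)$ and $\chi(p)$ of the two Satake parameters are conjugate in $G^\vee$. Taking $p\equiv-1$ modulo the conductors and applying Lemma~\ref{lem:conj} gives $\xi(-1)=\sigma$. So every $\Pi$ in $I^H_c$ has the same archimedean component
\[
\pi^H\ =\ \chi_\infty\otimes J_\infty\,,
\]
which is the Langlands element of $\psi$ for the split group $H(\R)$. At least one $\Pi$ does occur, namely $\chi\otimes J$, by part \ref{l:res} of Theorem~\ref{thm:local}.

For $q=q_1,q_2$, part \ref{l:ell} of Theorem~\ref{thm:local} and the Weyl integration formula provide $f^H_q$ as in Proposition~\ref{prop:compare} with $\tr J_q(f^H_q)\neq0$. We may take it supported so near the identity that all twisting characters are trivial on its support. Then all the representations $\Pi$ have the same trace on our test function, and they occur with positive multiplicities. Hence
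\begin{equation}\label{eq:Hside}
I^H_c(f^H_\infty f^H_{q_1}f^H_{q_2})\ =\ C\,\tr\pi^H(f^H_\infty)\,,\qquad C\neq0\,.
\end{equation}

\begin{lem}\label{lem:singleton}
The character of $\pi^H$ equals $\eta^H_\psi$.
\end{lem}
\begin{proof}
By \eqref{eq:Hside} and part 1) of Proposition~\ref{prop:compare}, the character of $\pi^H$ is stable. As a member of the packet of $\psi$, the representation $\pi^H$ is special unipotent for $\cO_H^\vee$ \cite[Corollary~27.13]{ABV}.

Barbasch and Trapa \cite{BT} describe the stable combinations of special unipotent representations attached to an even orbit in terms of its special piece. When the special piece is the orbit itself, their result says that these combinations are spanned by the characters $\eta^H_{\psi'}$ of the unipotent parameters $\psi'$ with that orbit. (Transfer to inner forms commutes with coherent continuation, so one may work either on the split form or on all inner forms at once.)

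This applies here, because every maximal orbit in the boundary of a semiregular orbit is special. For principal orbits that orbit is the subregular one, and for the exceptional orbits in \eqref{eq:semiregular} this is read from the closure diagrams. For $D_n(a_k)$, with partition $[a,b]$, the maximal boundary orbits have partitions $[a,b-2,1,1]$ and $[a-2,b+2]$, the latter being replaced by $[a-1,b+1]$ when $a=b+2$. All of these are special.

Thus $\pi^H=\sum_{\psi'}b_{\psi'}\,\eta^H_{\psi'}$. The Langlands parameter of each $\psi'$ is a closed orbit in the parameter space of \cite{ABV}. Its Langlands element therefore occurs once in $\eta^H_{\psi'}$ and not at all in the other terms. Comparing the coefficients of these elements gives $b_\psi=1$, and $b_{\psi'}=0$ for the other parameters.
\end{proof}

\noindent\textbf{The contribution of $G$.}
Take a prime $p\equiv1\pmod{q_1q_2}$. Any representation contributing to $I^G_c$ has as its component at $p$ the spherical representation with parameter $p^\lambda$. Since $\cO^\vee$ is distinguished in $G^\vee$, part \ref{l:ind} of Theorem~\ref{thm:local} applies to $G^*$. It shows that only the discrete spectrum contributes to $I_c^G$.

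For an irreducible unitary representation $\pi'$ of $G(\R)$, put
\[
b(\pi')\ =\ \sum_{\Pi}m(\Pi)\,\tr\Pi_{q_1}(f_{q_1})\,\tr\Pi_{q_2}(f_{q_2})\,.
\]
The sum is over the representations $\Pi$ in the discrete spectrum with $\Pi_\infty\cong\pi'$ and Satake parameters $c$, and $m(\Pi)$ is the multiplicity. Combining part 2) of Proposition~\ref{prop:compare}, \eqref{eq:Hside}, Lemma~\ref{lem:singleton}, and \eqref{eq:endoscopy}, we obtain
\begin{equation}\label{eq:final}
\sum_{\pi'}b(\pi')\,\tr\pi'(f_\infty)\ =\ C\sum_\pi\epsilon_\pi\,\tr\tau_\pi(s)\,\tr\pi(f_\infty)
\end{equation}
for all $f_\infty$, with $C\neq0$.

The left-hand side converges absolutely, and every $\pi$ on the right has infinitesimal character $\lambda$. Arthur's multipliers allow us to discard the $\pi'$ with other infinitesimal characters \cite[Chapter~2, \S15]{AC}. Finitely many terms remain, and linear independence of characters gives
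\[
b(\pi)\ =\ C\,\epsilon_\pi\,\tr\tau_\pi(s)
\]
for every member $\pi$ of the packet. If $\tr\tau_\pi(s)\neq0$, then the sum defining $b(\pi)$ is not empty. This proves Theorem~\ref{thm:precise}. \qed

\medskip
\noindent{\bf Remarks:}

1) Pulling automorphic forms back to the simply connected cover of $G$ shows that the irreducible constituents of the pullbacks of these $\pi$ are automorphic too.

2) Proposition~\ref{prop:compare} does not use that $s$ is self-centralizing. The obstacle in the excluded cases of Theorem~\ref{thm:main} is \eqref{eq:Hside}. When $\cO^\vee_H$ is not semiregular, Arthur's conjectures predict further automorphic representations of $H$ with the same Satake parameters as $J$, so the conclusion of Theorem~\ref{thm:rigid} is not expected to hold. The same obstacle for $H=G^*$ is what separates Theorem~\ref{thm:precise} from Arthur's multiplicity formula.

\begin{thebibliography}{AAAAA}
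\setlength{\itemsep}{0pt}

\bibitem[ABV]{ABV} J. Adams, D. Barbasch, and D. Vogan, {\it The Langlands classification and irreducible characters for real reductive groups}, Progress in Math. {\bf 104}, Birkh\"auser, 1992.

\bibitem[AIMV]{AIMV} J. Adams, A. Ionov, L. Mason-Brown, and D. Vogan, {\it The unitarity of Arthur packets for real reductive groups}, arXiv:2606.01609.

\bibitem[A1]{A1} J. Arthur, {\it On some problems suggested by the trace formula}, Lecture Notes in Math. {\bf 1041} (1983), 1--49.

\bibitem[A2]{A2} J. Arthur, {\it Unipotent automorphic representations: conjectures}, Ast\'erisque {\bf 171--172} (1989), 13--71.

\bibitem[A3]{A3} J. Arthur, {\it The invariant trace formula II. Global theory}, J. Amer. Math. Soc. {\bf 1} (1988), 501--554.

\bibitem[A4]{A4} J. Arthur, {\it On local character relations}, Selecta Math. {\bf 2} (1996), 501--579.

\bibitem[AC]{AC} J. Arthur and L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies {\bf 120}, 1989.

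\bibitem[Au]{Au} A.-M. Aubert, {\it Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. {\bf 347} (1995), 2179--2189.

\bibitem[BC]{BC} D. Barbasch and D. Ciubotaru, {\it Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. {\bf 135} (2013), 1633--1674.

\bibitem[BCT]{BCT} D. Barbasch, D. Ciubotaru, and P. Trapa, {\it Dirac cohomology for graded affine Hecke algebras}, Acta Math. {\bf 209} (2012), 197--227.

\bibitem[BM1]{BM1} D. Barbasch and A. Moy, {\it A unitarity criterion for $p$-adic groups}, Invent. Math. {\bf 98} (1989), 19--37.

\bibitem[BM2]{BM2} D. Barbasch and A. Moy, {\it Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. {\bf 6} (1993), 611--635.

\bibitem[BT]{BT} D. Barbasch and P. Trapa, {\it Stable combinations of special unipotent representations}, Contemp. Math. {\bf 557} (2011).

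\bibitem[BV]{BV} D. Barbasch and D. Vogan, {\it Unipotent representations of complex semisimple groups}, Ann. of Math. {\bf 121} (1985), 41--110.

\bibitem[BoM]{BoM} W. Borho and R. MacPherson, {\it Partial resolutions of nilpotent varieties}, Ast\'erisque {\bf 101--102} (1983), 23--74.

\bibitem[CMO]{CMO} D. Ciubotaru, L. Mason-Brown, and E. Okada, {\it Wavefront sets of unipotent representations of reductive $p$-adic groups I}, arXiv:2112.14354.

\bibitem[CD]{CD} L. Clozel and P. Delorme, {\it Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs}, I, Invent. Math. {\bf 77} (1984), 427--453; II, Ann. Sci. \'Ecole Norm. Sup. {\bf 23} (1990), 193--228.

\bibitem[CM]{CM} D. Collingwood and W. McGovern, {\it Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DHO]{DHO} M. De Martino, V. Heiermann, and E. Opdam, {\it Residue distributions, iterated residues, and the spherical automorphic spectrum}, arXiv:2207.06773.

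\bibitem[G]{G} W. T. Gan, {\it A Siegel--Weil formula for exceptional groups}, J. Reine Angew. Math. {\bf 528} (2000), 149--181.

\bibitem[GGJ]{GGJ} W. T. Gan, N. Gurevich, and D. Jiang, {\it Cubic unipotent Arthur parameters and multiplicities of square integrable automorphic forms}, Invent. Math. {\bf 149} (2002), 225--265.

\bibitem[GGS]{GGS} R. Gomez, D. Gourevitch, and S. Sahi, {\it Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier {\bf 71} (2021), 239--286.

\bibitem[Ha]{Ha} T. Hales, {\it On the fundamental lemma for standard endoscopy: reduction to unit elements}, Canad. J. Math. {\bf 47} (1995), 974--994.

\bibitem[He]{He} D. Hegde, {\it A simple construction of the automorphic residual spectrum}, arXiv:2608.19129.

\bibitem[HM]{HM} J. Hundley and S. D. Miller, {\it On Arthur's unitarity conjecture for split real groups}, arXiv:1908.04363.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, {\it Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. {\bf 87} (1987), 153--215.

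\bibitem[KO]{KO} D. Kazhdan and A. Okounkov, {\it On the unramified Eisenstein spectrum}, arXiv:2203.03486.

\bibitem[Ki]{Ki} H. Kim, {\it Exceptional modular form of weight 4 on an exceptional domain contained in $\C^{27}$}, Rev. Mat. Iberoamericana {\bf 9} (1993), 139--200.

\bibitem[KS]{KS} T. Kobayashi and G. Savin, {\it Global uniqueness of small representations}, Math. Z. {\bf 281} (2015), 215--239.

\bibitem[Ko]{Ko} R. Kottwitz, {\it Stable trace formula: elliptic singular terms}, Math. Ann. {\bf 275} (1986), 365--399.

\bibitem[KoS]{KoS} R. Kottwitz and D. Shelstad, {\it Foundations of twisted endoscopy}, Ast\'erisque {\bf 255} (1999).

\bibitem[L]{L} R. Langlands, {\it Les d\'ebuts d'une formule des traces stable}, Publ. Math. Univ. Paris VII {\bf 13}, 1983.

\bibitem[Mi]{Mi} S. D. Miller, {\it Residual automorphic forms and spherical unitary representations of exceptional groups}, Ann. of Math. {\bf 177} (2013), 1169--1179.

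\bibitem[Mo]{Mo} C. M\oe glin, {\it Orbites unipotentes et spectre discret non ramifi\'e}, Compositio Math. {\bf 77} (1991), 1--54.

\bibitem[MW1]{MW1} C. M\oe glin and J.-L. Waldspurger, {\it Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. {\bf 196} (1987), 427--452.

\bibitem[MW2]{MW2} C. M\oe glin and J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. {\bf 113}, 1995.

\bibitem[Mu]{Mu} W. M\"uller, {\it The trace class conjecture in the theory of automorphic forms}, Ann. of Math. {\bf 130} (1989), 473--529.

\bibitem[N]{N} B. C. Ng\^o, {\it Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES {\bf 111} (2010), 1--169.

\bibitem[Ro]{Ro} J. Rogawski, {\it An application of the building to orbital integrals}, Compositio Math. {\bf 42} (1980), 417--423.

\bibitem[Sh]{Sh} D. Shelstad, {\it $L$-indistinguishability for real groups}, Math. Ann. {\bf 259} (1982), 385--430; {\it Tempered endoscopy for real groups I}, Contemp. Math. {\bf 472} (2008).

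\bibitem[So]{So} E. Sommers, {\it A generalization of the Bala--Carter theorem for nilpotent orbits}, Int. Math. Res. Not. (1998), 539--562.

\bibitem[W]{W} J.-L. Waldspurger, {\it Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu {\bf 5} (2006), 423--525.

\end{thebibliography}
\end{document}
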